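\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\xx}{\mathfrak{x}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Counting commuting matrices and ideals\\ over finite fields}
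\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a congruence which expresses a weighted count of ideals of finite colength in a polynomial ring over $\F_q$ through unweighted counts. We deduce that, for a suitable $n$ and all large $d$, the number of $d$-tuples of commuting $n\times n$ matrices over $\F_q$ is not a polynomial in $q$, even on residue classes. We also deduce that the class of the Hilbert scheme $\Hilb^n(\A^d)$ in the Grothendieck ring of varieties need not be a polynomial in the class of the affine line. In both cases the obstruction comes from cusp forms for $\SL_2(\Z)$.
\end{abstract}

\section{Introduction}\label{intro}

Let $n$ and $d$ be positive integers. For a prime power $q$, let $\kappa_{n,d}(q)$ be the number of $d$-tuples of pairwise commuting matrices in $\M_n(\F_q)$. Let $\nu_{n,d}(q)$ be the number of such tuples in which every matrix is nilpotent.

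A commuting tuple is a module structure over $\F_q[y_1,\ldots,y_d]$, and cyclic modules correspond to ideals. The ideals of colength $n$ are parametrised by the Hilbert scheme $\Hilb^n(\A^d)$. Write $\mm$ for the ideal generated by the variables. Let $H_{n,d}\subseteq\Hilb^n(\A^d)$ be the projective scheme of those ideals $I$ which contain $\mm^n$, and let $G_{n,d}\subseteq H_{n,d}$ be defined by the further condition $I\subseteq\mm^2$. Put
$$
h_{n,d}(q)=|H_{n,d}(\F_q)|,\qquad g_{n,d}(q)=|G_{n,d}(\F_q)|.
$$
This paper answers the following two questions in the negative.

\begin{question}\label{q1}
Is $\kappa_{n,d}(q)$ a polynomial in $q$ for all $n$ and $d$?
\end{question}

\begin{question}\label{q2}
Is the class of $\Hilb^n(\A^d)$ in the Grothendieck ring of complex varieties a polynomial in $\mathbb L=[\A^1]$ for all $n$ and $d$?
\end{question}

For $d=2$ the answers are positive, by theorems of W.~Feit and N.J.~Fine~\cite{FF} and of G.~Ellingsrud and S.A.~Str\o mme~\cite{ES}. U.B.~Sharma~\cite{Sh} showed that the number of simultaneous conjugacy classes of commuting $d$-tuples is a polynomial when $n\le4$. M.~Graffeo, S.~Monavari, R.~Moschetti and A.T.~Ricolfi~\cite{GMMR} computed the class of $H_{n,d}$ for $n\le8$ and all $d$; it is a polynomial in $\mathbb L$.

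In the other direction, J.~Jelisiejew~\cite{Je} proved that Hilbert schemes of points have arbitrary singularities up to retraction, and G.~Farkas, R.~Pandharipande and A.~Sammartano~\cite{FPS} found irrational components. These results concern pieces of the Hilbert scheme. They do not decide either question, because non-polynomial contributions of different pieces might cancel. The same difficulty is discussed in~\cite{PS} for conjugacy classes of unitriangular matrices.

We get round it by showing that the total counts contain a finer one. For $I\in G_{n,e}$, let $\Lambda_I$ be the image of $I$ in $\mm^2/\mm^3$. This is a space of quadratic forms; let $X_I\subseteq\PP^{e-1}$ be its zero locus. Define
$$
\xi^m_{n,e}(q)=\sum_{I\in G_{n,e}(\F_q)}|X_I(\F_{q^m})|.
$$
Let $\Phi_m$ be the $m$-th cyclotomic polynomial. The congruence below holds in the ring of counting functions defined in Section~\ref{prelim}.

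\begin{thm}\label{formula}
Let $n$ and $e$ be positive integers, and let $m\ge5$ be a prime greater than $n$. There is an integer $c$, depending only on $e$ and $m$, such that
$$
\xi^m_{n,e}\equiv g_{n+3m,\,e+m}-g_{n+2m,\,e}-\Bigl(e+\frac{m+1}{2}\Bigr)g_{n+m,\,e}-c\,g_{n,e}\pmod{\Phi_m(q)}.
$$
\end{thm}

The left-hand side is a sum over a variety which does not depend on $m$. When $n=15$ and $e=4$, some of the $X_I$ are elliptic curves, and these contribute cusp forms of weight $m+3$. For large $m$, the rest of $G_{15,4}$ has too small a dimension to cancel them.

Call a function on prime powers \emph{potentially polynomial} if, for some $N$, it agrees with a polynomial at all $q\equiv1\pmod N$. This includes every function that is polynomial on residue classes, even if finitely many characteristics are disregarded. Theorem~\ref{formula} leads to the following answers.

\begin{thm}\label{comm}
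There exists $n$ such that, for all sufficiently large $d$, the function $\kappa_{n,d}$ is not potentially polynomial. The same holds for the number of commuting $d$-tuples in $\GL_n(\F_q)$, and for the number of simultaneous conjugacy classes of commuting $d$-tuples in $\M_n(\F_q)$ or in $\GL_n(\F_q)$.
\end{thm}

\begin{thm}\label{hilb}
There exists $n\le858$ such that, for all sufficiently large $d$, the Hodge--Deligne polynomial $E(\Hilb^n(\A^d);u,v)$ is not a polynomial in $uv$. Hence the class of $\Hilb^n(\A^d)$ does not lie in $\Z[\mathbb L]$, and its number of $\F_q$-points is not potentially polynomial.
\end{thm}

For ideals supported at the origin, and for nilpotent matrices, we can say more.

\begin{thm}\label{level}
Let $m\ge281$ be a prime. Suppose $n$ is large enough in terms of $m$, and $d$ is large enough in terms of $m$ and $n$. Then the Hodge--Deligne polynomials of $H_{n,d}$ and of the variety of $d$-tuples of commuting nilpotent $n\times n$ matrices each contain a monomial of the form $u^{j+m+2}v^j$. In particular, $h_{n,d}$ and $\nu_{n,d}$ are not potentially polynomial.
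\end{thm}

The proofs need many variables. They do not decide either question for $d=3$, nor do they single out a particular pair $(n,d)$.

\begin{remark}
The strategy is taken from A.~Evseev's work on parabolic subgroups~\cite{Ev}. He showed that adjoining a large block turns a count into a sum of counts on the original space, in which each object carries an extra flag~\cite[Theorem~1.1]{Ev}. He then solved for the term with the finest flag~\cite[Theorem~1.2]{Ev}, so that polynomiality of a coarse count forces polynomiality of a fine one. We do this twice, once with a block of variables and once with a block of basis vectors.

Evseev obtains his sum from Brauer's lemma on dual actions. We obtain ours from the fixed points of a torus, which is why it is only a congruence. This use of tori is in the spirit of~\cite{BM} and~\cite{RSW}. The way in which cusp forms obstruct polynomiality is familiar from moduli of pointed elliptic curves~\cite{De,Ge}.
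\end{remark}

Section~\ref{prelim} introduces counting functions and records the facts from Hodge theory that we need. Section~\ref{reduction} reduces Theorems~\ref{comm} and~\ref{hilb} to statements about nilpotent matrices and about $G_{n,e}$. In Section~\ref{torus} we prove a fixed-point congruence, and in Section~\ref{block} we derive Theorem~\ref{formula} from it. Section~\ref{fifteen} finds the cusp forms and completes the proofs for Hilbert schemes. Section~\ref{invert} passes from ideals to commuting matrices.

\bigskip
\noindent\textit{Notation and definitions}
\begin{itemize}
\item Varieties are over $\Q$ unless stated otherwise, and may be reducible;
\item $K$ is an algebraic closure of $\F_q$, and $F$ is the $q$-power Frobenius map;
\item $Y^f$ is the set of points of $Y$ fixed by a map or a group $f$;
\item $\binom{a}{b}_q$ is the number of $b$-dimensional subspaces of $\F_q^a$;
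\item $s_k$ is the dimension of the space of cusp forms of weight $k$ for $\SL_2(\Z)$, so $s_k>0$ for even $k\ge16$;
\item $\beta_{n,r}(q)$ is the number of $r$-dimensional subspaces $U\le\M_n(\F_q)$ that consist of pairwise commuting nilpotent matrices;
\item $\beta^t_{n,r}(q)$ is the number of these $U$ for which $U\F_q^n$, the sum of the images of the elements of $U$, has codimension $t$ in $\F_q^n$.
\end{itemize}

\section{Preliminary results}\label{prelim}

We identify two functions on prime powers if they agree in all but finitely many characteristics. A variety $Y$ then has a well-defined \emph{counting function} $q\mapsto|Y(\F_q)|$, computed from any model over $\Z$. Let $\R$ be the $\Q$-span of all counting functions. It is a ring containing $\Q[q]$. Two elements of $\R$ are \emph{congruent modulo $\Phi_m(q)$} if their difference lies in $\Phi_m(q)\R$. In proving identities in $\R$ we may assume that the characteristic is large.

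The Hodge--Deligne polynomial of $Y$ is
$$
E(Y)=\sum_{i,j,k}(-1)^k\,h^{i,j}\bigl(H^k_c(Y(\mathbb C))\bigr)\,u^iv^j .
$$
It is symmetric in $u$ and $v$, and it has degree at most $\dim Y$ in each of them.

\begin{thm}[N.M.~Katz~\cite{Ka}]\label{katz}
Let $B$ be a finitely generated subring of $\mathbb C$, and let $Y$ and $Y'$ be separated $B$-schemes of finite type.
\begin{enumerate}[(i)]
\item If $|Y(\F_q)|=|Y'(\F_q)|$ for every homomorphism from $B$ to a finite field $\F_q$, then $E(Y)=E(Y')$.
\item If there is a polynomial $f$ such that $|Y(\F_q)|=f(q)$ for every such homomorphism, then $E(Y)=f(uv)$.
\end{enumerate}
\end{thm}

By (i), $E$ extends to a ring homomorphism $\R\to\Q[u,v]$, which sends $q$ to $uv$. By (ii), applied with $B=\Z[1/N,\exp(2\pi i/N)]$, a variety whose counting function is potentially polynomial has $E(Y)\in\Z[uv]$.

If $f\in\R$ and $E(f)=\sum a_{ij}u^iv^j$, define, for $\lambda\ge1$,
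$$
E_\lambda(f)=\sum_j a_{j+\lambda,j}\,T^j\in\Q[T].
$$
We shall use the following properties without comment. First, $E_\lambda(qf)=T E_\lambda(f)$, so $E_\lambda$ turns a congruence modulo $\Phi_m(q)$ into one modulo $\Phi_m(T)$. Secondly, $E_\lambda$ vanishes on the counting function of any variety of dimension less than $\lambda$. Thirdly, $E(f)$ is a polynomial in $uv$ if and only if $E_\lambda(f)=0$ for all $\lambda\ge1$.

Let $C_{a,b}$ be the elliptic curve $y^2=x^3+ax+b$, and let
$$
\epsilon_j(q)=\sum_{\substack{a,b\in\F_q\\ 4a^3+27b^2\ne0}}|C_{a,b}(\F_q)|^j .
$$
This is the counting function of the $j$-fold fibre power of the Weierstrass family.

\begin{lem}\label{cusp}
If $\lambda>j+1$, then $E_\lambda(\epsilon_j)=0$. If $j\ge2$ is even, then
$$E_{j+1}(\epsilon_j)=-s_{j+2}\,(T-1).$$
\end{lem}

\begin{proof}
Let $\mathbb V_k$ be the $k$-th symmetric power of the first cohomology of the universal elliptic curve over $\mathcal M_{1,1}$. By the Eichler--Shimura isomorphism (see~\cite{De,Ge}), the Hodge--Deligne polynomial of $H^*_c(\mathcal M_{1,1},\mathbb V_k)$ is $uv$ for $k=0$, is zero for odd $k$, and is $-1-s_{k+2}(u^{k+1}+v^{k+1})$ for even $k\ge2$.

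The alternating sum of the cohomology sheaves of the $j$-fold fibre power is $(1-\mathbb V_1+\mathbb L)^j$, where $\mathbb L$ stands for $\Q(-1)$. This is $(-1)^j\mathbb V_j$ plus a $\Z[\mathbb L]$-linear combination of the $\mathbb V_k$ with $k<j$. The base of the Weierstrass family is a principal $\Gm$-bundle over $\mathcal M_{1,1}$, which contributes the factor $uv-1$.
\end{proof}

\section{Reduction to the nilpotent case}\label{reduction}

The first identity below is known; compare~\cite{GMMR}.

\begin{lem}\label{ident}
For all $n,d\ge1$,
\begin{align}
h_{n,d}&=\sum_{e=0}^{n-1}\binom{d}{e}_q q^{(d-e)(n-1-e)}\,g_{n,e},\label{hg}\\
\nu_{n,d}&=\sum_{r=0}^{n^2}\beta_{n,r}\prod_{i=0}^{r-1}(q^d-q^i),\label{nb}\\
|\GL_n(\F_q)|\,h_{n,d}&=(q^n-q^{n-1})\sum_{r=0}^{n^2}\beta^1_{n,r}\prod_{i=0}^{r-1}(q^d-q^i).\label{hb}
\end{align}
\end{lem}

\begin{proof}
Let $A$ be a commutative local $\F_q$-algebra of dimension $n$, with residue field $\F_q$ and embedding dimension $e$. There are $q^{d(n-1-e)}\prod_{i<e}(q^d-q^i)$ surjections $\F_q[y_1,\ldots,y_d]\to A$ that send $\mm$ to the maximal ideal. Each ideal in $H_{n,d}$ with quotient isomorphic to $A$ is the kernel of $|\Aut A|$ of them. Comparing with the case $d=e$ and summing over $A$, we get~\eqref{hg}.

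Sorting tuples by their linear span gives~\eqref{nb}. Both sides of~\eqref{hb} count commuting nilpotent $d$-tuples together with a cyclic vector.
\end{proof}

\begin{cor}\label{larged}
Fix $n$ and $\lambda$. If $E_\lambda(g_{n,e})\ne0$ for some $e$, then $E_\lambda(h_{n,d})\ne0$ for all but finitely many $d$. If $E_\lambda(\beta_{n,r})\ne0$ for some $r$, then $E_\lambda(\nu_{n,d})\ne0$ for all but finitely many $d$.
\end{cor}

\begin{proof}
By~\eqref{hg}, $E_\lambda(h_{n,d})$ is the value at $X=T^d$ of a fixed non-trivial $\Q(T)$-linear combination of the polynomials $X^{n-1-e}\prod_{i<e}(X-T^i)$. These vanish to different orders at $X=0$, so the combination is non-zero and has finitely many roots. For the second statement use~\eqref{nb} and the polynomials $\prod_{i<r}(X-T^i)$, which have different degrees.
\end{proof}

\begin{prop}\label{redhilb}
Suppose $E_\lambda(g_{n_1,e})\ne0$ for some $\lambda$ and $e$. Then there exists $n\le n_1$ such that $E(\Hilb^n(\A^d))\notin\Z[uv]$ for all but finitely many $d$.
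\end{prop}

\begin{proof}
Choose the least $n$ such that some $E(g_{n,e'})$ is not in $\Z[uv]$. By~\eqref{hg}, $E(h_{k,d})\in\Z[uv]$ for all $k<n$ and all $d$. By Corollary~\ref{larged}, $E(h_{n,d})\notin\Z[uv]$ for all but finitely many $d$.

Write
$$
1+\sum_{k\ge1}E(h_{k,d})\,z^k=\prod_{i,j,k}(1-u^iv^jz^k)^{-a_{ijk}} .
$$
By the formula of J.~Cheah~\cite{Ch} (see also~\cite{GLM}), the series $\sum_kE(\Hilb^k(\A^d))z^k$ is obtained from this product by replacing each $u^iv^j$ with $u^{i+d}v^{j+d}$. We have $a_{ijk}=0$ whenever $i\ne j$ and $k<n$. Therefore $E(\Hilb^n(\A^d))-(uv)^dE(h_{n,d})\in\Z[uv]$, and the result follows.
\end{proof}

\begin{prop}\label{redcomm}
If some $\nu_{n,d}$ is not potentially polynomial, then Theorem~\ref{comm} holds.
\end{prop}

\begin{proof}
A rational function over $\Q$ that takes integer values at infinitely many integers is a polynomial. So, for integer-valued functions, we may replace `polynomial' by `rational function' in the definition of a potentially polynomial function.

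Choose the least $n$ such that some $\nu_{n,d}$ is not potentially polynomial. Suppose $\nu_{n,d}$ were potentially polynomial for $n^2+1$ values of $d$. Solving the corresponding equations~\eqref{nb}, we would find that all $\beta_{n,r}$ are potentially polynomial, and hence so are all $\nu_{n,d}$. Thus $\nu_{n,d}$ fails to be potentially polynomial for all large $d$.

Let $\kappa^i_{k,d}(q)$ be the number of commuting $d$-tuples in $\M_k(\F_q)$ whose first $i$ entries are invertible, and let $V=\Gm^i\times\A^{d-i}$ over $\F_q$. Decomposing a finite module according to its support, we obtain
$$
\sum_{k\ge0}\frac{\kappa^i_{k,d}(q)}{|\GL_k(\F_q)|}\,z^k
=\prod_{P}\;\sum_{k\ge0}\frac{\nu_{k,d}(q^{\deg P})}{|\GL_k(\F_{q^{\deg P}})|}\,z^{k\deg P},
$$
where $P$ runs through the closed points of $V$. The number of closed points of a given degree is a polynomial in $q$. Comparing the coefficients of $z^n$ and using the minimality of $n$, we see that $\kappa^i_{n,d}-|V(\F_q)|\,\nu_{n,d}$ is potentially polynomial. Hence, for large $d$, no $\kappa^i_{n,d}$ is potentially polynomial.

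By the orbit-counting formula, the two numbers of conjugacy classes in Theorem~\ref{comm} are $\kappa^1_{n,d+1}/|\GL_n(\F_q)|$ and $\kappa^{d+1}_{n,d+1}/|\GL_n(\F_q)|$.
\end{proof}

\section{Action of a cyclotomic torus}\label{torus}

Let $m\ge3$ be odd, and let $\zeta$ be a primitive complex $m$-th root of unity. Index the standard basis of the natural module of $\GL_m$ by $\Z/m$, and let $\sigma$ be the permutation matrix of $i\mapsto i+1$. Let $S$ be the subtorus of the diagonal torus whose character group is $\Z[\zeta]$ and which acts on the $i$-th basis vector with weight $\zeta^i$. Then $\sigma$ normalises $S$.

In any representation of $\GL_m$ over $\F_q$, the semilinear map $\sigma F$ carries the weight space of weight $w$ (over $K$) onto that of weight $\zeta w$. Hence, in a subquotient that is stable under both $S$ and $\sigma F$, the non-zero weights occur in orbits of size $m$, with the same multiplicity throughout an orbit.

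For a quasi-projective variety $Z$ with an action of $C=\langle\sigma\rangle$, let $Z^\natural(q)$ be the average of $|Z(K)^{cF}|$ over the generators $c$ of $C$. For every subgroup $C'\le C$,
$$
\sum_{c\in C'}|Z(K)^{cF}|=|C'|\cdot|(Z/C')(\F_q)| .
$$
By M\"obius inversion, $Z^\natural\in\R$. In particular $\xi^m_{n,e}\in\R$: it equals $Z^\natural$, where $Z$ is the $m$-fold fibre power of the family $(X_I)$ over $G_{n,e}$ and $\sigma$ permutes the factors.

\begin{prop}\label{fixed}
Let $V$ be a finite dimensional rational representation of $\GL_m$, and let $Y\subseteq\PP(V)$ be a closed $\GL_m$-stable subvariety. Let $f(q)$ be the number of points of $Y(K)$ fixed by both $S$ and $\sigma F$. Then $f\in\R$ and
$$
|Y(\F_q)|\equiv f(q)\pmod{\Phi_m(q)}.
$$
\end{prop}

\begin{proof}
By Lang's theorem, each $c\in C$ has the form $a^{-1}F(a)$ with $a\in\GL_m(K)$. Then $y\mapsto ay$ is a bijection from $Y(K)^{cF}$ to $Y(\F_q)$. So $Y^\natural$ is the counting function of $Y$. The generators of $C$ are conjugate under the permutations $i\mapsto ji$, $j\in(\Z/m)^\times$, and these normalise $S$. So $(Y^S)^\natural=f$.

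Let $V=\bigoplus_wV_w$ be the weight decomposition for $S$. For a set $\Sigma$ of weights, let $\PP_\Sigma\subseteq\PP(V)$ consist of the points whose component in $V_w$ is non-zero precisely for $w\in\Sigma$. Put $Y_\Sigma=Y\cap\PP_\Sigma$. Then $Y^S$ is the union of the $Y_\Sigma$ with $|\Sigma|=1$. If $c$ generates $C$, then $cF$ has no fixed point on $Y_\Sigma$ unless $\zeta\Sigma=\Sigma$. It therefore suffices to show that $Y_\Sigma^\natural\in\Phi_m(q)\R$ when $\zeta\Sigma=\Sigma$ and $|\Sigma|>1$.

The variety $\PP_\Sigma$ is a principal bundle over $\prod_{w\in\Sigma}\PP(V_w)$ for the torus $\Gm^\Sigma/\Gm$, and $S$ acts through its image $S'$ in that torus. Hence $Y_\Sigma$ is a principal $S'$-bundle over a quasi-projective variety $Z$, and $C$ acts compatibly on $Z$. The character group of $S'$ is spanned by the differences of elements of $\Sigma$, so it is a non-zero ideal of $\Z[\zeta]$. A generator $c$ of $C$ acts on it with characteristic polynomial $\Phi_m$, whence $|S'(K)^{cF}|=\Phi_m(q)$. By Lang's theorem, the fibre over each point of $Z(K)^{cF}$ contains exactly $\Phi_m(q)$ fixed points of $cF$. Thus $Y_\Sigma^\natural=\Phi_m(q)Z^\natural$.
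\end{proof}

We shall apply this to closed subvarieties of Grassmannians, in their Pl\"ucker embeddings.

\section{Adjoining a block of variables}\label{block}

In this section $\GL_m$ acts on the polynomial ring in $y_1,\ldots,y_e$ and $x_i$ ($i\in\Z/m$). It fixes the $y_j$ and acts naturally on the span of the $x_i$.

\begin{proof}[Proof of Theorem~\ref{formula}]
We apply Proposition~\ref{fixed} to $G_{n+3m,\,e+m}$. Let $I$ be a $K$-point fixed by $S$ and $\sigma F$. Put $A=K[y,x]/I$, and let $\xx$ be the ideal of $A$ generated by the $x_i$.

As $m$ is prime, every integer relation between the $\zeta^i$ is a multiple of $\sum_i\zeta^i=0$. So the monomials of degree less than $m$ in the $x_i$ have distinct weights. In particular, for $1\le j\le4$ the weight $0$ does not occur in $\xx^j/\xx^{j+1}$, and the dimension of this space is a multiple of $m$. Since $\xx$ is nilpotent and $\dim A<4m$, it follows that $\xx^4=0$.

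The weight spaces of $K[y,x]/(x)^4$ are the spaces $K[y]\mu$, where $\mu$ is a monomial of degree at most $3$ in the $x_i$. Hence
$$
I=\bigoplus_\mu I_\mu\,\mu
$$
for ideals $I_\mu$ of $K[y]$, each containing a power of $\mm$, with $I_\mu=K[y]$ for $\deg\mu\ge4$. Such a family defines a fixed point of $G_{n+3m,\,e+m}$ if and only if the colengths add up to $n+3m$ and
\begin{enumerate}[(i)]
\item $I_\mu\subseteq I_{\mu'}$ whenever $\mu$ divides $\mu'$;
\item $I_{\sigma\mu}=F(I_\mu)$ for all $\mu$;
\item $I_1\subseteq\mm^2$ and $I_{x_0}\subseteq\mm$.
\end{enumerate}
The group $\langle\sigma\rangle$ acts freely on the monomials of degrees $1$, $2$ and $3$. Put $Q=q^m$. By (ii), the ideal $I_1$ is defined over $\F_q$, and the remaining data are one ideal over $\F_Q$ for each orbit of monomials. Let $k$ be the sum of the colengths of the latter ideals. Then $1\le k\le3$ and $I_1\in G_{n+(3-k)m,\,e}(\F_q)$.

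Fix $I_1$. There are $\binom e1_Q$ ideals of colength $2$ over $\F_Q$ that contain it. An ideal of colength $3$ either contains $\mm^2$ or has quotient $\F_Q[t]/(t^3)$. There are $\binom e2_Q$ ideals of the first kind, and they all contain $I_1$. Those of the second kind are the kernels of the maps $y_j\mapsto a_jt+b_jt^2$ with $a\ne0$, and each arises from $(Q-1)Q$ maps. Such a map kills $I_1$ if and only if $a$ represents a point of $X_{I_1}$. So the number of ideals of colength $3$ containing $I_1$ is
$$
\binom e2_Q+Q^{e-1}|X_{I_1}(\F_Q)| .
$$

There are $(m+1)/2$ orbits of quadratic monomials. Sorting by the colength of $I_{x_0}$, we find that the number of ways to complete $I_1$ is
$$
\begin{array}{ll}
1&\text{if }k=1,\\[4pt]
\binom e1_Q+\frac{m+1}2&\text{if }k=2,\\[4pt]
\binom e2_Q+Q^{e-1}|X_{I_1}(\F_Q)|+\frac{m+1}2\binom e1_Q+c'&\text{if }k=3.
\end{array}
$$
Here $c'$ counts the families with $k=3$ and $I_{x_0}=\mm$. In these, every $I_\mu$ with $\mu\ne1$ is $\mm$ or $K[y]$, so $c'$ depends only on $m$. Since $Q\equiv1\pmod{\Phi_m(q)}$, summing over $I_1$ gives the theorem, with $c=\binom e2+e(m+1)/2+c'$.
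\end{proof}

A simpler instance of the same argument lets us increase the colength.

\begin{lem}\label{shift}
If $m\ge3$ is odd and $m>n$, then $g_{n+m,\,e+m}\equiv g_{n,e}\pmod{\Phi_m(q)}$.
\end{lem}

\begin{proof}
Let $I\in G_{n+m,\,e+m}(K)$ be fixed by $S$ and $\sigma F$. The space $\mm^2/I$ has dimension $n-1-e<m$, so its only weight is $0$. The products $x_iy_j$ and $x_ix_j$ have non-zero weights because $m$ is odd, so they lie in $I$. Thus $I$ is generated by these products and by an arbitrary member of $G_{n,e}(\F_q)$. Now apply Proposition~\ref{fixed}.
\end{proof}

\section{Ideals of colength fifteen}\label{fifteen}

Write $G=G_{15,4}$. Call $I\in G$ \emph{elliptic} if $\dim\Lambda_I=2$ and the scheme $X_I\subseteq\PP^3$ is a smooth curve. This curve then has degree $4$ and genus $1$. Write $\xi^m_{15,4}=\xi'+\xi''$, where $\xi'$ is the part of the sum that comes from elliptic ideals. Throughout this section, $m\ge281$ is a prime.

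\begin{lem}\label{dim}
We have $\dim G\le280$.
\end{lem}

\begin{proof}
The quotient by $I\in G$ has a basis of monomials
$$1,\ y_1,\ldots,y_4,\ b_1,\ldots,b_{10},$$
listed in order of degree, in which those of degree at least $j$ span the image of $\mm^j$. There are finitely many possible lists. Given the list, $I$ is determined by the expansions of the ten products $y_iy_j$ in $b_1,\ldots,b_{10}$, and of the products $y_ib_j$ in $b_{j+1},\ldots,b_{10}$. These involve $100+4\cdot45=280$ coefficients.
\end{proof}

\begin{lem}\label{rest}
We have $\xi''\in\R$ and $E_{m+2}(\xi'')=0$.
\end{lem}

\begin{proof}
Let $I$ be non-elliptic, and give $X=X_I$ its reduced structure. If $\dim\Lambda_I\le1$, then $X$ is $\PP^3$ or a quadric. If $\dim\Lambda_I\ge2$ and the forms in $\Lambda_I$ have a common linear factor, then $X$ is the union of a plane and a linear space of dimension at most $1$.

In the remaining case, $X$ lies in a curve $D$ which is a complete intersection of two quadrics from $\Lambda_I$. If $D$ is smooth, then $\dim\Lambda_I\ge3$ and $X$ is finite. If $D$ is not smooth, then all its components are rational. Indeed, $D$ has degree $4$ and arithmetic genus $1$, and it contains no plane cubic, since otherwise both quadrics would contain the plane.

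Suppose $X$ is defined over $\F_Q$. For a smooth quadric, a pair of planes, and a set of dimension at most $1$ respectively, $|X(\F_Q)|$ equals
\begin{gather*}
Q^2+1+Q\,\#\{\text{rulings}\},\qquad Q+1+Q^2\,\#\{\text{planes}\},\\
(Q+1)\,\#\{\text{curves}\}-\#\{\text{branches}\}+\#\{\text{singular points}\}+\#\{\text{isolated points}\}.
\end{gather*}
Here `curves' means one-dimensional components, `branches' means branches at singular points, and $\#$ counts the members of a set that are defined over $\F_Q$. In all other cases, $|X(\F_Q)|$ is a polynomial in $Q$ determined by the geometric type of $X$. Each of the sets displayed has at most $12$ members over $K$: there are at most $8$ isolated points by B\'ezout's theorem, and a reduced curve of degree at most $4$ has at most $6$ singular points and $12$ branches at them.

Divide the non-elliptic locus into finitely many locally closed subvarieties, over each of which the geometric type is constant and these sets form finite \'etale covers. This stratification persists in all but finitely many characteristics. A permutation of at most $12$ objects has the same fixed points as its $m$-th power. So, for $I\in G(\F_q)$, a member of one of the sets is defined over $\F_{q^m}$ if and only if it is defined over $\F_q$.

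It follows that $\xi''$ is a $\Z[q]$-linear combination of the counting functions of the strata and their covers. By Lemma~\ref{dim}, all these varieties have dimension less than $m+2$.
\end{proof}

\begin{lem}\label{fibre}
Let $D\subseteq\PP^3$ be a smooth complete intersection of two quadrics over $\F_q$. The number of elliptic $I\in G(\F_q)$ with $X_I=D$ is
$$
q^4\binom{12}{2}_q+q^{15}\,|D(\F_q)| .
$$
\end{lem}

\begin{proof}
Let $P_j$ be the space of forms of degree $j$ in $y_1,\ldots,y_4$, and let $\Lambda\le P_2$ be the pencil defining $D$. Two forms spanning $\Lambda$ are coprime, so multiplication $P_1\otimes\Lambda\to P_3$ is injective. Note that $\dim P_3=20$.

Make $\bigoplus_jP_j^*$ a module by $(y\psi)(f)=\psi(yf)$. Then $I\mapsto I^\perp$ identifies the ideals to be counted with the $15$-dimensional submodules $W$ satisfying
$$
W\cap(P_0^*\oplus P_1^*\oplus P_2^*)=W_0,\qquad\text{where }W_0=P_0^*\oplus P_1^*\oplus\Lambda^\perp .
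$$
As $\dim W_0=13$, there are two further independent leading terms. They lie either both in degree $3$, or in degrees $3$ and $4$.

In the first case, they span an arbitrary $2$-dimensional subspace of the $12$-dimensional space $(P_1\Lambda)^\perp\le P_3^*$. The module $W$ is then given by an arbitrary linear map from this subspace to $P_2^*/\Lambda^\perp$. This gives $q^4\binom{12}2_q$ modules.

In the second case, take $\psi=\psi_4+\psi_3+\cdots\in W$ with $\psi_j\in P_j^*$ and $\psi_4\ne0$. The space $P_1\psi_4$ is $1$-dimensional, so $\psi_4$ is killed by a hyperplane $L\le P_1$. Hence $\psi_4$ is a multiple of evaluation at the point $p\in\PP^3(\F_q)$ defined by $L$. Fix a vector representing $p$, and $t\in P_1$ with $t(p)=1$. Scale $\psi$ so that $\psi_4$ is evaluation at this vector. Then
$$W=W_0\oplus\langle\psi,t\psi\rangle .$$
A subspace of this form is a submodule if and only if $t^2\psi\in W_0$ and $L\psi\subseteq W_0$. The first condition says that $p\in D$. The second says that $\psi_3$ vanishes on the $6$-dimensional space $L\Lambda$.

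So, for each $p\in D(\F_q)$, there are $q^{14}$ choices for $\psi_3$ and $q^2$ choices for $\psi_2$ modulo $\Lambda^\perp$. The module $W$ determines $\psi$ modulo $W_0$ up to adding a multiple of $t\psi$. Hence each $p$ gives $q^{15}$ modules.
\end{proof}

\begin{prop}\label{elliptic}
We have
$$
E_{m+2}(\xi^m_{15,4})=-s_{m+3}\,T^{21}(T^2-1)(T^3-1)(T^4-1).
$$
\end{prop}

\begin{proof}
Giving a curve $D$ as in Lemma~\ref{fibre} is equivalent to giving, up to isomorphism, a curve of genus $1$, a line bundle of degree $4$ and a basis of its sections up to a scalar. A curve of genus $1$ over $\F_q$ has a rational point, so it underlies an elliptic curve $C$, unique up to isomorphism. It has $|C(\F_q)|$ line bundles of degree $4$, and it has $|C(\F_q)|\,|\Aut C|$ automorphisms as an unpointed curve. Therefore, for any isomorphism invariant $f$,
$$
\sum_Df(D)=|\PGL_4(\F_q)|\sum_C\frac{f(C)}{|\Aut C|}=\frac{|\PGL_4(\F_q)|}{q-1}\sum_{a,b}f(C_{a,b}).
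$$

Put $N=|C(\F_q)|$. Then $|C(\F_{q^m})|=q^m+1-\alpha^m-\bar\alpha^m$, where $\alpha+\bar\alpha=q+1-N$ and $\alpha\bar\alpha=q$. Since $m$ is odd, this is a monic polynomial of degree $m$ in $N$, with coefficients in $\Z[q]$ that do not depend on $C$. By Lemma~\ref{fibre},
$$
\xi'=\frac{|\PGL_4(\F_q)|}{q-1}\Bigl(q^{15}\epsilon_{m+1}+\sum_{j=0}^mb_j(q)\,\epsilon_j\Bigr)
$$
for some polynomials $b_j$. Now $|\PGL_4(\F_q)|=q^6(q^2-1)(q^3-1)(q^4-1)$, and the result follows from Lemmas~\ref{cusp} and~\ref{rest}.
\end{proof}

\begin{cor}\label{three}
The map $E_{m+2}$ is non-zero on at least one of
$$
g_{15+m,\,4},\qquad g_{15+2m,\,4},\qquad g_{15+3m,\,4+m}.
$$
\end{cor}

\begin{proof}
By Lemma~\ref{dim}, $E_{m+2}(g_{15,4})=0$. If the statement were false, Theorem~\ref{formula} would show that $\Phi_m(T)$ divides $E_{m+2}(\xi^m_{15,4})$. This contradicts Proposition~\ref{elliptic}, because $s_{m+3}>0$.
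\end{proof}

Taking $m=281$, so that $15+3m=858$, and applying Proposition~\ref{redhilb}, we obtain Theorem~\ref{hilb}.

\begin{cor}\label{alln}
For every sufficiently large $n$, we have $E_{m+2}(h_{n,d})\ne0$ for all but finitely many $d$.
\end{cor}

\begin{proof}
Suppose $E_{m+2}(g_{n,e})\ne0$. This polynomial has only finitely many cyclotomic factors. By Lemma~\ref{shift}, $E_{m+2}(g_{n+l,\,e+l})\ne0$ for all large odd $l$. Starting from Corollary~\ref{three}, we reach all large colengths of one parity. Starting again from one of those, we reach all large colengths of the other parity. Now apply Corollary~\ref{larged}.
\end{proof}

This is the part of Theorem~\ref{level} that concerns $H_{n,d}$.

\section{Inverting the formula for commuting matrices}\label{invert}

It remains to recover the cyclic modules from the count of all modules. We adjoin a block of basis vectors and then invert the resulting relations.

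\begin{prop}\label{top}
Let $m>n^2$ be odd. For $0\le r\le n^2$ and $k\ge1$,
$$
\beta_{n+m,\,r+km}\equiv2\sum_{t=1}^n\binom tk\,\beta^t_{n,r}\pmod{\Phi_m(q)}.
$$
\end{prop}

\begin{proof}
Let $V=K^n$ and $V'=V\oplus\bigoplus_{i\in\Z/m}Kv_i$. Let $\GL_m$ act trivially on $V$ and naturally on the span of the $v_i$. We apply Proposition~\ref{fixed} to the variety of $(r+km)$-dimensional spaces of commuting nilpotent endomorphisms of $V'$.

Let $e_{ij}$ be the matrix unit sending $v_j$ to $v_i$. The spaces
$$
\Hom(V,Kv_i),\qquad\Hom(Kv_i,V),\qquad Ke_{ij}\quad(i\ne j)
$$
have weights $\zeta^i$, $-\zeta^i$ and $\zeta^i-\zeta^j$. These weights are non-zero and pairwise distinct. Indeed, no power of $\zeta$ has order $2$ or $6$, and a non-zero sum of two complex numbers of modulus $1$ determines the summands up to order. The zero weight space is $\End(V)\oplus\bigoplus_iKe_{ii}$.

Let $U'$ be a point fixed by $S$ and $\sigma F$. It is the sum of its weight spaces. Suppose it contains $e_{ij}$ with $i\ne j$. Applying a power of $\sigma F$, we see that it contains $e_{j,2j-i}$. These two elements do not commute, so this case does not occur. Since the elements of $U'$ are nilpotent, its zero weight space $U$ lies in $\End(V)$. It is defined over $\F_q$.

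The rest of $U'$ is determined by the two subspaces
$$
U^+=U'\cap\Hom(V,Kv_0),\qquad U^-=U'\cap\Hom(Kv_0,V),
$$
which are defined over $\F_{q^m}$. A non-zero element of $U^+$ does not commute with a non-zero element of $U^-$, so one of the two spaces is zero. Since $\dim U\le n^2<m$, we have $\dim U=r$, and the other space has dimension $k$.

Suppose $U^-=0$. The product of any two maps from $V$ to $\bigoplus_iKv_i$ is zero. So $U$ may be any space counted by $\beta_{n,r}$, and the only condition on $U^+$ is that its elements vanish on $UV$. If $t=\dim V/UV$, there are $\binom tk_{q^m}$ choices for $U^+$. Transposition shows that the case $U^+=0$ contributes the same total. As $q^m\equiv1\pmod{\Phi_m(q)}$, the result follows.
\end{proof}

For $t\ge1$, the sum $\sum_{k\ge1}(-1)^{k-1}k\binom tk$ equals $1$ if $t=1$ and $0$ otherwise. Hence Proposition~\ref{top} may be solved for the term $t=1$.

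\begin{cor}\label{cyclic}
Let $m>n^2$ be odd. For $0\le r\le n^2$,
$$
2\,\beta^1_{n,r}\equiv\sum_{k=1}^n(-1)^{k-1}k\,\beta_{n+m,\,r+km}\pmod{\Phi_m(q)}.
$$
\end{cor}

We can now finish the proof of Theorem~\ref{level}. Let $m\ge281$ be a prime, and put $\lambda=m+2$. Suppose $E_\lambda(h_{n,d_0})\ne0$ for some $n$ and $d_0$. By~\eqref{hb}, there exists $r$ with $E_\lambda(\beta^1_{n,r})\ne0$. For all large odd $l$, this polynomial is not divisible by $\Phi_l(T)$. By Corollary~\ref{cyclic}, with $l$ in place of $m$, we then have $E_\lambda(\beta_{n+l,\,r'})\ne0$ for some $r'$. By Corollary~\ref{larged}, $E_\lambda(\nu_{n+l,\,d})\ne0$ for all but finitely many $d$.

Corollary~\ref{alln} allows us to start from an even $n$ and from an odd $n$, so every sufficiently large size of matrix is covered. This proves Theorem~\ref{level}. In particular, some $\nu_{n,d}$ is not potentially polynomial, and Theorem~\ref{comm} follows from Proposition~\ref{redcomm}.

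\begin{thebibliography}{99}

\bibitem{BM} M.~Brou\'e and G.~Malle, \emph{Th\'eor\`emes de Sylow g\'en\'eriques pour les groupes r\'eductifs sur les corps finis}, Math. Ann. \textbf{292} (1992), 241--262.

\bibitem{Ch} J.~Cheah, \emph{On the cohomology of Hilbert schemes of points}, J. Algebraic Geom. \textbf{5} (1996), 479--511.

\bibitem{De} P.~Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki 1968/69, expos\'e 355.

\bibitem{ES} G.~Ellingsrud and S.A.~Str\o mme, \emph{On the homology of the Hilbert scheme of points in the plane}, Invent. Math. \textbf{87} (1987), 343--352.

\bibitem{Ev} A.~Evseev, \emph{Conjugacy classes in parabolic subgroups of general linear groups}, with an appendix by A.~Evseev and G.~Wellen, arXiv preprint, January 2008.

\bibitem{FPS} G.~Farkas, R.~Pandharipande and A.~Sammartano, \emph{Irrational components of the Hilbert schemes of points}, arXiv preprint, 2024.

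\bibitem{FF} W.~Feit and N.J.~Fine, \emph{Pairs of commuting matrices over a finite field}, Duke Math. J. \textbf{27} (1960), 91--94.

\bibitem{Ge} E.~Getzler, \emph{Resolving mixed Hodge modules on configuration spaces}, Duke Math. J. \textbf{96} (1999), 175--203.

\bibitem{GMMR} M.~Graffeo, S.~Monavari, R.~Moschetti and A.T.~Ricolfi, \emph{The motive of the Hilbert scheme of points in all dimensions}, arXiv preprint, 2024.

\bibitem{GLM} S.M.~Gusein-Zade, I.~Luengo and A.~Melle-Hern\'andez, \emph{Power structure over the Grothendieck ring of varieties and generating series of Hilbert schemes of points}, Michigan Math. J. \textbf{54} (2006), 353--359.

\bibitem{Je} J.~Jelisiejew, \emph{Pathologies on the Hilbert scheme of points}, Invent. Math. \textbf{220} (2020), 581--610.

\bibitem{Ka} N.M.~Katz, \emph{$E$-polynomials, zeta-equivalence, and polynomial-count varieties}, appendix to T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. \textbf{174} (2008), 555--624.

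\bibitem{PS} I.~Pak and A.~Soffer, \emph{On Higman's $k(U_n(q))$ conjecture}, arXiv:1507.00411.

\bibitem{RSW} V.~Reiner, D.~Stanton and D.~White, \emph{The cyclic sieving phenomenon}, J. Combin. Theory Ser. A \textbf{108} (2004), 17--50.

\bibitem{Sh} U.B.~Sharma, \emph{Simultaneous similarity classes of commuting matrices over a finite field}, Linear Algebra Appl. \textbf{501} (2016), 48--97.

\end{thebibliography}

\end{document}
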